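\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\Rot}{\mathscr R}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Polylogarithmic roughness of the Bragg glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A three-dimensional elastic medium in a periodic random potential, such as the random field $XY$ model without vortices, is predicted to be only logarithmically rough. We prove that the mean square displacement which the disorder produces at distance $r$ is $O(\log^3 r)$. This holds at every temperature, for every periodic potential and for any number of components. Earlier rigorous bounds were powers of $r$. For scalar fields in a box of side $\ell$ we obtain $(\log\ell\,\log\log\ell)^2$ in three dimensions and $(\log\log\ell)^4$ in four. The underlying estimate also applies to the random field $O(n)$ model, vortices included. There it shows that averaged spin correlations decay, up to logarithms, at least like $r^{-1}$ in three dimensions and $r^{-5/3}$ in two. The proofs expand the free energy in a Fourier series in the random phases and use that its frequencies are integers.
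\end{abstract}

\keywords{XY model, random field, Bragg glass, random-phase sine-Gordon model, Imry--Ma phenomenon}
\subjclass[2020]{82B44}
\maketitle
\tableofcontents

\section{Introduction}

Crawford and Ruszel \cite{CR}, following \cite{C}, proved that a weak random field acting along one axis orders the $XY$ model. This paper treats the complementary case of a field with no preferred axis. Long range order is then impossible for $d\le4$ \cite{IM,AW}, and the question is how much order survives. We prove that in three dimensions, in the absence of vortices, the phase wanders by at most a power of the logarithm of the distance.

We begin with the models. Let $\Lambda=(\Z/L\Z)^d$ with $L\ge3$, and let $N\ge1$. For each $x\in\Lambda$ let $V_x:\R^N\to\R$ be continuous and $2\pi$-periodic in every coordinate. Let the phases $\alpha_x$ be independent and uniform on $(\R/2\pi\Z)^N$. The \emph{elastic model} has the Hamiltonian
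\begin{equation}\label{E:el}
\cH^\alpha(\phi)=\frac12\cE(\phi)+\sum_xV_x(\phi_x-\alpha_x),\qquad
\cE(\phi)=\sum_{\langle x,y\rangle}|\phi_x-\phi_y|^2,
\end{equation}
where the last sum is over nearest neighbor edges. Here $\phi:\Lambda\to\R^N$, and configurations that differ by a constant in $2\pi\Z^N$ are identified. We write $\langle\cdot\rangle$ for the Gibbs state with density proportional to $e^{-\beta\cH^\alpha}$, and $\E$ for the disorder average. For $\beta=\infty$, $\langle\cdot\rangle$ means evaluation at a ground state.

The \emph{random field $O(n)$ model}, $n\geq2$, has spins $\sigma_x\in\mathbb S^{n-1}$, independent standard Gaussian vectors $h_x\in\R^n$, and the Hamiltonian
\begin{equation}\label{E:On}
\cH^h(\sigma)=\frac12\cE(\sigma)-\eps\sum_xh_x\cdot\sigma_x .
\end{equation}
For $n=2$ its \emph{vortex-free} version, also called the random-phase sine-Gordon model, is
\begin{equation}\label{E:sg}
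\cH^h(\phi)=\frac12\cE(\phi)-\eps\sum_xh_x\cdot\sigma_x,\qquad\sigma_x=(\cos\phi_x,\sin\phi_x),\quad\phi_x\in\R .
\end{equation}
Conditionally on the lengths $|h_x|$, this is \eqref{E:el} with $V_x=-\eps|h_x|\cos$.

A first guess at the size of $\phi$ comes from linearizing the potential. Then $\phi$ is $\eps\Delta^{-1}$ applied to a white noise, as is the fluctuation field of \cite{CR}. Its increments over distance $r$ have variance $\eps^2r^{4-d}$, with a logarithmic correction for $d=2,4$. This is Larkin's calculation \cite{La}; see \cite{DHP2} for a rigorous study of linear disorder. The linearization fails once the increments reach the period. Beyond that length the Hamiltonian has many metastable states and there is no small parameter.

Physicists predict that periodicity then almost stops the growth. Villain and Fernandez \cite{VF}, Nattermann \cite{Na}, Korshunov \cite{Ko}, and Giamarchi and Le Doussal \cite{GL} arrived at
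\begin{equation}\label{E:pred}
\E\langle|\phi_x-\phi_y|^2\rangle\sim A\log|x-y|\qquad(d=3),
\end{equation}
with $A$ independent of temperature and disorder strength. The phase so described was named the Bragg glass in \cite{GL}. It is the standard picture of vortex lattices in impure superconductors and of pinned charge density waves. The corresponding predictions are $\log\log r$ for $d=4$ \cite{CGL}, and $\log^2r$ for $d=2$ at low temperature \cite{CO,TD}. All of them rest on uncontrolled approximations. For the model \eqref{E:On} with $n=2$ and $d=3$, Fisher \cite{Fi} argued that the Bragg glass is stable against vortices when $\eps$ is small. Its spin correlations should decay like $r^{-\eta}$ with $\eta$ between about $1$ and $1.1$ \cite{GL,Fe}.

The closest mathematical work is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}. Their localization theorem covers periodic disorder. For ground states in a box of side $\ell$ it bounds $\E|\phi_x|$ by $\ell^{(4-d)/4}$ for $d\le3$ and by $\log\ell$ for $d=4$. Their argument applies equally to non-periodic disorder, for which they prove power-law roughness when $d\leq3$, so it cannot lead to \eqref{E:pred}. For \eqref{E:On}, Dario, Harel and Peled \cite{DHP} made the theorem of Aizenman and Wehr quantitative. They bound the magnetization of a box by an inverse power of its side for $d=2,3$, uniformly in the boundary condition. Exponent inequalities for such models are derived in the physics literature from the Schwartz--Soffer inequality \cite{SS} together with scaling assumptions; see \cite{Fe}.

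\subsection{Main Theorem}
Let $|z|$ be the distance from $z$ to $0$ in $\Lambda$, and put
\[
\rho_2(r)=r^{2/3},\qquad\rho_3(r)=\log^3(2+r),\qquad\rho_4(r)=\log(2+r).
\]
In the three theorems below, $C$ is an absolute constant.

\begin{theorem}\label{T:main}
Let $d\in\{2,3,4\}$. For all $L$, $N$, all potentials $(V_x)$, all $\beta\in(0,\infty]$ and all $z\in\Lambda$,
\begin{equation}\label{E:main}
\frac1{|\Lambda|}\sum_{x\in\Lambda}\E\,|\langle\phi_{x+z}-\phi_x\rangle|^2\le CN\rho_d(|z|).
\end{equation}
If $d=3$ and $V_x$ does not depend on $x$, then for all $x,y\in\Lambda$
\begin{equation}\label{E:main2}
\E\langle|\phi_x-\phi_y|^2\rangle\le CN\big[\log^3(2+|x-y|)+\beta^{-1}\big].
\end{equation}
\end{theorem}

Thus the roughness exponent of the three-dimensional elastic model is zero. Since $C$ does not depend on the potentials, they may be random, provided that they are independent of $\alpha$. Inequality \eqref{E:main2} then holds whenever their law is translation invariant, and in particular for \eqref{E:sg}.

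For scalar fields the FKG inequality gives more. In the critical dimension it yields a power of the predicted iterated logarithm.

\begin{theorem}\label{T:scalar}
Consider \eqref{E:el} in $Q=\{1,\dots,\ell-1\}^d$, $\ell\ge16$, with $\phi=0$ outside $Q$. For $d\in\{2,3,4\}$, all potentials and all $\beta\in(0,\infty]$, we have $|Q|^{-1}\sum_{x\in Q}\E|\langle\phi_x\rangle|^2\le CN\rho_d(\ell)$. If $N=1$, then
\[
\frac1{|Q|}\sum_{x\in Q}\E\langle\phi_x\rangle^2\le
\begin{cases}C(\log\ell\,\log\log\ell)^2,&d=3,\\ C(\log\log\ell)^4,&d=4.\end{cases}
\]
\end{theorem}

The third theorem bounds the order from above, and it allows vortices.

\begin{theorem}\label{T:spin}
Consider \eqref{E:On} with any $n\geq2$, or \eqref{E:sg} with $n=2$. For all $\eps>0$, $\beta\in(0,\infty]$ and every cube $B\subset\Lambda$ of side $2\le r\le L$,
\[
\frac1{|B|^2}\sum_{x,y\in B}\E\langle\sigma_x\cdot\sigma_y\rangle\le Cn(1+\eps^{-2})(1+\beta^{-2})
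\begin{cases}r^{-5/3}\log r,&d=2,\\ r^{-1}\log^2r,&d=3.\end{cases}
\]
\end{theorem}

For $d=3$ this gives $\eta\ge1$, which is the value suggested by the Imry--Ma argument and is close to the predicted exponent. For $d=2$ it rules out the slow decay of the Kosterlitz--Thouless phase at every temperature and field strength. Unlike the bounds of \cite{DHP}, it is proved for periodic boundary conditions only.

These results stop short of the full Bragg glass picture. We do not obtain the first power of the logarithm in \eqref{E:pred}, nor a lower bound on the roughness, nor stability against vortices. For $d=2$ our roughness bound is still a power.

\subsection{A proof sketch}
Let $F(\alpha)$ be the free energy, and let $u$ be a bump of height one and width $r$. Shifting $\alpha$ by $Wu$ preserves the law of the disorder, a symmetry which goes back to \cite{SVBO}. If $\phi$ fluctuates by $W$ on scale $r$, this shift changes $F$ by at least the elastic energy $W^2r^{d-2}$. This is one half of the scaling relation of \cite{DEHP}.

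On the other hand, the potentials are periodic, so the shift amounts to inserting about $W$ domain walls. Suppose that each wall contributes a variance at most proportional to its area, as in the Fisher--Huse bound for spin glasses \cite{FH}, and that the variances add. Then $W^4r^{2d-4}\lesssim Wr^{d-1}$, that is, $W\lesssim r^{(3-d)/3}$. Dimension three is exactly marginal.

We know nothing about the independence of walls, and we replace it by arithmetic. The Fourier modes of $F$ are indexed by integer vectors $q\in\Z^\Lambda$. A mode contributes at most $2W|(q,u)|$ times its weight to the variance of the change in $F$. Now $u$ is an average of indicators $b$ of balls, and $|(q,b)|\le(q,b)^2$ because $(q,b)$ is an integer. Summing over modes bounds the variance by $W$ times the variance of the flux of $\nabla\langle\phi\rangle$ through a sphere. In $d=3$ the latter is at most the area of the sphere times the mean square displacement $\Sigma$ accumulated on scales up to $r$. Hence each dyadic scale adds at most $W^2\lesssim\Sigma^{2/3}$ to $\Sigma$, and so $\Sigma\lesssim\log^3r$.

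Section \ref{S:not} isolates the property of $F$ that we use and constructs the test functions. Section \ref{S:multi} carries out the argument above and proves Theorem \ref{T:main}. Theorems \ref{T:scalar} and \ref{T:spin} are proved in Sections \ref{S:scalar} and \ref{S:spin}. Three elementary lemmas are stated where they are needed and proved in Section \ref{S:proofs}.

\section{Notation: free energies, charges and test functions}\label{S:not}

Throughout, $d\in\{2,3,4\}$, and $a\lesssim b$ means $a\le Cb$ with an absolute constant $C$. For functions on $\Lambda$ we write $(f,u)=\sum_xf_xu_x$, $\tau_xu=u(\cdot-x)$ and $\Av_x=|\Lambda|^{-1}\sum_x$. For $k\in\Lambda^*=\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$ let $\hat f(k)=\sum_xf_xe^{-ik\cdot x}$. The operator $-\Delta$, defined by $\cE(u)=(u,-\Delta u)$, has symbol $\zeta_k=4\sum_i\sin^2(k_i/2)\asymp|k|^2$.

\subsection{Admissible free energies}
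\begin{definition}
A smooth function $F:(\R/2\pi\Z)^\Lambda\to\R$ is \emph{admissible} if $\partial_u^2F\le\cE(u)$ everywhere, for every $u\in\R^\Lambda$. Here $\partial_u$ is the derivative in the direction $u$.
\end{definition}

Let $\Rot_\alpha$ rotate the vector at each site $x$ by the angle $\alpha_x$ in the $(e_1,e_2)$-plane. We write $\Var$ for the variance in the Gibbs state.

\begin{lemma}\label{L:adm}
Let $\beta<\infty$.
\begin{enumerate}
\item In the elastic model, freeze all but one of the $N$ components of the phases. Denote the remaining component by $\alpha$ and the corresponding component of the field by $\phi$. Then $F(\alpha)=-\beta^{-1}\log\int e^{-\beta\cH^\alpha}$ is admissible, and
\begin{equation}\label{E:grad}
\nabla F=-\langle\Delta\phi\rangle,\qquad\beta\,\E\Var[(\Delta\phi,u)]=\cE(u).
\end{equation}
The same holds in $Q$ with the Dirichlet Laplacian and its energy $\cE_Q$.
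\item Let $\Phi(h)=-\beta^{-1}\log\int e^{-\beta\cH^h}$ for \eqref{E:On} or \eqref{E:sg}. For every $h$, the function $F_h(\alpha)=\Phi(\Rot_\alpha h)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), substitute $\phi=\psi+\alpha$. This gives
\[
F(\alpha)=\tfrac12\cE(\alpha)-\beta^{-1}\log\int e^{\beta(\Delta\psi,\alpha)}e^{-\beta\cH^0(\psi)}\,d\psi .
\]
So $F$ is smooth, $\nabla F=-\langle\Delta\phi\rangle$, and $\partial_u^2F=\cE(u)-\beta\Var[(\Delta\phi,u)]$. Periodicity gives $\E\partial_u^2F=0$.

For \eqref{E:sg}, (2) is a case of (1). For \eqref{E:On}, replace $\sigma$ by $\Rot_\alpha\sigma$ in the integral. The Hamiltonian then depends on $\alpha$ only through $-\sum_{\langle x,y\rangle}\sigma_x\cdot\Rot_{\alpha_y-\alpha_x}\sigma_y$, whose second derivative along $u$ is at most $\cE(u)$. Finally, $\partial_u^2F_h$ is the Gibbs average of this second derivative minus $\beta$ times a variance.
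\end{proof}

It is enough to prove the theorems for $\beta<\infty$. Indeed, as $\beta\to\infty$ the free energy $F_\beta$ converges pointwise to the ground state energy $F_\infty$, and $\frac12\cE-F_\beta$ is convex. Hence $\nabla F_\beta\to\nabla F_\infty$ wherever $F_\infty$ is differentiable, which is almost everywhere. At such a point $\alpha$ every ground state satisfies $-\Delta\phi=\nabla F_\infty(\alpha)$, because $\alpha'\mapsto\cH^{\alpha'}(\phi-\alpha+\alpha')$ touches $F_\infty$ from above. So the increments of the ground state are almost surely unique and are the limits of the thermal averages, and Fatou's lemma applies. The same reasoning for the concave function $\Phi$, whose gradient is $-\eps\langle\sigma\rangle$, covers Theorem \ref{T:spin}.

\subsection{Charges}
Let $F$ be admissible, $\alpha$ uniform, and $f=\nabla F(\alpha)$. Expand
\[
F(\alpha)=\sum_{q\in\Z^\Lambda}c_qe^{i(q,\alpha)} .
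\]
We call the frequencies $q$ \emph{charges}. By Parseval's identity in $\alpha$, for $u\in\R^\Lambda$,
\begin{equation}\label{E:D}
D(u):=\E[F(\alpha+u)-F(\alpha)]^2=\sum_q|c_q|^2|e^{i(q,u)}-1|^2,\qquad
\E(f,u)^2=\sum_q|c_q|^2(q,u)^2 .
\end{equation}
Put $S(k)=|\Lambda|^{-2}\E|\hat f(k)|^2$. By Parseval's identity in space,
\begin{equation}\label{E:S}
\Av_x\E(f,\tau_xu)^2=\sum_kS(k)|\hat u(k)|^2 .
\end{equation}
Along a constant direction $F$ is concave and bounded, hence constant, so $S(0)=0$. The quantities to be estimated are
\[
a_0=\sum_kS(k),\qquad a_j=16^j\sum_{|k|\le2^{-j}}S(k)\quad(j\ge1).
\]
Note that $a_j=0$ when $2^{j-1}>L$. With $A_0=\{|k|>\frac12\}$ and $A_j=\{2^{-j-1}<|k|\le2^{-j}\}$,
\begin{equation}\label{E:shell}
\sum_{k\in A_j}S(k)\zeta_k^{-2}\lesssim a_j .
\end{equation}
By \eqref{E:grad}, $a_j$ therefore bounds the contribution of scale $2^j$ to the mean square displacement.

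\subsection{Test functions built from balls}
Fix a smooth function $\chi:\R^d\to[0,1]$, supported in the unit ball and not identically zero. For $1\le s\le r\le L$ and $y\in\R^d$ define functions on $\Lambda$ by
\[
b^s_y(x)=\#\{\nu\in\Z^d:|x+L\nu-y|\le s\},\qquad u^{r,s}=s^{-d}\int_{\R^d}\chi(y/r)\,b^s_y\,dy .
\]
A \emph{bump of scale $r$} is a convex combination of the functions $u^{r,s}$, $1\le s\le r$. Since $b^s_y$ is integer valued, every $q\in\Z^\Lambda$ satisfies $|(q,b^s_y)|\le(q,b^s_y)^2$. Therefore
\begin{equation}\label{E:int}
|(q,\tau_xu^{r,s})|\le s^{-d}\int_{|y-x|\le r}(q,b^s_y)^2\,dy .
\end{equation}

\begin{lemma}\label{L:balls}
\begin{enumerate}
\item A bump $u$ of scale $r$ vanishes for $|x|>2r$. It satisfies $\cE(u)\lesssim r^{d-2}$, $|\Delta u|\lesssim r^{-2}$, and $|\hat u(k)|\gtrsim r^d$ for $|k|\le1/(2r)$.
\item For every $g:\Lambda\to\R$ and $1\le s\le L$,
\[
\int_{[0,L)^d}(g,b^s_y)^2\,dy\lesssim\frac{s^{2d}}{|\Lambda|}\sum_{k\in\Lambda^*}\frac{|\hat g(k)|^2}{(1+s|k|)^{d+1}} .
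\]
\end{enumerate}
\end{lemma}

\section{The multi-scale argument}\label{S:multi}

In this section $F$ is any admissible function. We first show that a large force on some scale produces large fluctuations of $F$ under shifts on that scale.

\begin{lemma}\label{L:force}
Let $j\ge1$, $r=2^{j-1}\le L$, and let $u$ be a bump of scale $r$. For every $t>0$,
\[
a_j\lesssim t^{-2}r^{4-2d}\Av_xD(t\tau_xu)+t^2 .
\]
\end{lemma}

\begin{proof}
Admissibility gives $F(\alpha\pm tu)-F(\alpha)\le\pm t(f,u)+\frac12t^2\cE(u)$. Choose the sign for which the linear term is nonpositive. Then
\[
t|(f,u)|\le\max_\pm|F(\alpha\pm tu)-F(\alpha)|+\tfrac12t^2\cE(u),
\]
and so $\E(f,u)^2\le4t^{-2}D(tu)+\frac12t^2\cE(u)^2$. Apply this to $\tau_xu$ and average over $x$. By \eqref{E:S} and Lemma \ref{L:balls}(1), the left side becomes $\gtrsim r^{2d-4}a_j$, while $\cE(u)^2\lesssim r^{2d-4}$.
\end{proof}

The next proposition is the basis of all three theorems.

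\begin{proposition}\label{P:key}
For every admissible $F$ and every $j\ge0$ we have $a_j\lesssim\omega_j$, where
\[
\omega_j=2^{2j/3}\quad(d=2),\qquad\omega_j=(j+1)^2\quad(d=3),\qquad\omega_j=1\quad(d=4).
\]
\end{proposition}

\begin{proof}
As a function of $\alpha_x$, the force $f_x$ is periodic, has mean zero, and has derivative at most $\cE(\delta_x)=2d$. Hence $|f_x|\le4\pi d$, and $a_0=\Av_x\E f_x^2\lesssim1$.

Let $j\ge1$, $r=2^{j-1}\le L$ and $u=u^{r,r}$. From $|e^{i\theta}-1|^2\le2|\theta|$, \eqref{E:int} and both identities in \eqref{E:D},
\[
D(t\tau_xu)\le2t\sum_q|c_q|^2|(q,\tau_xu)|\le2t\,r^{-d}\int_{|y-x|\le r}\E(f,b^r_y)^2\,dy .
\]
Average over $x$. Each $y$ is within distance $r$ of $O(r^d)$ points of $\Z^d$, so Lemma \ref{L:balls}(2) gives
\[
\Av_xD(t\tau_xu)\lesssim\frac t{|\Lambda|}\int_{[0,L)^d}\E(f,b^r_y)^2\,dy\lesssim t\,r^{2d}\sum_k\frac{S(k)}{(1+r|k|)^{d+1}} .
\]
In the last sum, the shell $A_i$ with $i<j$ contributes $\lesssim2^{-(d+1)(j-i)}16^{-i}a_i$. The ball $|k|\le2^{-j}$ contributes at most $16^{-j}a_j$. Thus
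\[
\Av_xD(t\tau_xu)\lesssim t\,r^{2d-4}\,\Sigma_j,\qquad\Sigma_j:=\sum_{i=0}^j2^{(3-d)(j-i)}a_i .
\]
Lemma \ref{L:force} now gives $a_j\lesssim\Sigma_j/t+t^2$ for all $t>0$. Optimizing in $t$,
\begin{equation}\label{E:rec}
a_j\lesssim\Sigma_j^{2/3}.
\end{equation}
This also holds for $j=0$, because $a_0\lesssim1$, and for $2^{j-1}>L$, where $a_j=0$.

In each of the three dimensions, $\sum_{i\le j}2^{(3-d)(j-i)}\omega_i\lesssim\omega_j^{3/2}$. The number $A=\max_ja_j/\omega_j$ is finite, as only finitely many $a_j$ are nonzero. By \eqref{E:rec}, $A\lesssim A^{2/3}$, and so $A\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Treat one component at a time, conditionally on the other components of the phases. Let $v_x=\langle\phi_x-\phi_0\rangle$. By Lemma \ref{L:adm}, $-\Delta v=f$ is the gradient of an admissible function. By \eqref{E:shell} and Proposition \ref{P:key},
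\[
\Av_x\E(v_{x+z}-v_x)^2=\sum_{k\ne0}\frac{S(k)}{\zeta_k^2}|e^{ik\cdot z}-1|^2
\lesssim\sum_{j\ge0}\omega_j\min(1,4^{-j}|z|^2)\lesssim\rho_d(|z|).
\]
This proves \eqref{E:main}. If $V_x$ does not depend on $x$, all terms of the average are equal. To add the thermal fluctuations, take $u$ with $-\Delta u=\delta_x-\delta_y$ in \eqref{E:grad}. For $d=3$ this gives
\[
\beta\,\E\Var(\phi_x-\phi_y)=\cE(u)\le\frac4{|\Lambda|}\sum_{k\ne0}\zeta_k^{-1}\lesssim1 ,
\]
and \eqref{E:main2} follows.
\end{proof}

The same proof applies if $\cE$ is replaced by any translation invariant quadratic form on $(\R^N)^\Lambda$ which lies between two positive multiples of $\cE$, with $C$ depending on these multiples. Indeed, a multiple of $F$ is then admissible in each component, and $|\hat v(k)|\le C\zeta_k^{-1}|\hat f(k)|$ as vectors. This covers anisotropic elasticity and, after a linear change of variables, any lattice of periods.

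\section{Scalar fields}\label{S:scalar}

\subsection{From the box to the torus}
Let $v(\alpha)=\langle\phi\rangle$ and $F_Q(\alpha)$ be the mean and the free energy in $Q$, for one component. Let $\Lambda$ have side $L=2\ell$, and let $\{\pm1\}^d$ act on it by changing the signs of coordinates. We identify functions on $Q$ with functions on $\Lambda$ that are odd in each coordinate. Under this identification the Dirichlet Laplacian becomes $\Delta$. Define $\Pi:\R^\Lambda\to\R^Q$ by
\[
(\Pi u)_x=\sum_{\gamma\in\{\pm1\}^d}\gamma_1\cdots\gamma_d\,u_{\gamma x}.
\]
This map sends independent uniform phases on $\Lambda$ to independent uniform phases on $Q$, and $\cE_Q(\Pi u)\le2^d\cE(u)$. Hence $F(\alpha)=2^{-d}F_Q(\Pi\alpha)$ is admissible. Its gradient is $f=-\Delta w$, where $w(\alpha)$ is the odd extension of $2^{-d}v(\Pi\alpha)$. Put
\[
m^2=\Av_z\E w_z^2\asymp\frac1{|Q|}\sum_{x\in Q}\E v_x^2,\qquad J=\lceil\log_2L\rceil .
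\]
Since $w$ has spatial mean zero, \eqref{E:shell} and Proposition \ref{P:key} give
\begin{equation}\label{E:m}
m^2=\sum_{k\ne0}S(k)\zeta_k^{-2}\lesssim\sum_{j=0}^Ja_j\lesssim\rho_d(\ell).
\end{equation}
This is the first assertion of Theorem \ref{T:scalar}. For the rest of the section $N=1$ and $d\in\{3,4\}$.

\subsection{The response to a shift}
Monotonicity bounds the change of $w$ under a shift from one side. The next lemma turns such a bound into a bound on the second moment.

\begin{lemma}\label{L:one}
Let $X,X'$ be square integrable with the same law, and suppose that $X-X'\le a$ almost surely, where $a\geq0$. Then $\E(X-X')^2\le8a\,\E|X|$.
\end{lemma}

\begin{lemma}\label{L:resp}
Let $u$ be a translate of a bump. For all $z\in\Lambda$ and $t>0$,
\[
\E[w_z(\alpha+tu)-w_z(\alpha)]^2\lesssim\min\big(t\,\E|w_z|,\ \E w_z^2\big).
\]
\end{lemma}

\begin{proof}
The second bound holds because shifts preserve the law of $\alpha$. For the first we work in $Q$, whose Green function satisfies $0\le G(x,y)\lesssim(1+|x-y|)^{2-d}$.

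Let $g\ge0$ and $\theta=Gg$. The substitution $\phi'=\phi+\theta$ turns $\cH^{\alpha-\theta}(\phi)$ into $\cH^\alpha(\phi')-(g,\phi')$ plus a constant. The pair interaction is ferromagnetic. By the FKG inequality \cite{FKG}, the covariances of the variables $\phi'_x$ are nonnegative, whatever the single-site potentials. So their means increase with $g$, which gives
\[
v(\alpha)-v(\alpha-\theta)\le\theta .
\]
By Lemma \ref{L:one}, $\E[v_z(\alpha-\theta)-v_z(\alpha)]^2\le8\theta_z\E|v_z|$.

Now take $g=-\Delta\Pi u$, with positive and negative parts $g_\pm$. If $u$ has scale $r$, then $|g|\lesssim r^{-2}$ and $g$ is supported on $O(r^d)$ sites. Hence $0\le Gg_\pm\lesssim1$. The shift $t\Pi u$ is the difference of the shifts $tGg_+$ and $tGg_-$. The claim follows from the triangle inequality and the shift invariance of the law of $\alpha$.
\end{proof}

\subsection{A local form of the integrality bound}
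Fix $1\le j\le J$ and $r=2^{j-1}$. Let $I_j=\{r\}$ if $d=3$, and $I_j=\{1,2,4,\dots,r\}$ if $d=4$. Put
\[
\kappa_j=1/|I_j|,\qquad u=\kappa_j\sum_{s\in I_j}u^{r,s}.
\]
In four dimensions, balls of different radii detect different frequencies. This is the source of the factor $\kappa_j=1/j$ in the next lemma.

\begin{lemma}\label{L:local}
If $\xi:\Lambda\to\R$ and $q=-\Delta\xi$ is integer valued, then
\[
|(q,\tau_xu)|\lesssim\kappa_j\,r^{d-4}\sum_{z:\,|z-x|\le3r}\xi_z^2 .
\]
\end{lemma}

\begin{proof}
Let $\xi'$ equal $\xi$ for $|z-x|\le3r$ and vanish elsewhere. For $|y-x|\le r$ and $s\le r$ we have $(q,b^s_y)=(-\Delta\xi',b^s_y)$. By \eqref{E:int} and Lemma \ref{L:balls}(2),
\[
|(q,\tau_xu)|\lesssim\kappa_j\,(\xi',\xi')\,\max_k\sum_{s\in I_j}\frac{s^d|k|^4}{(1+s|k|)^{d+1}} .
\]
For $d=3$ the maximum is at most $1/r$. For $d=4$ the summand is at most $\min\{(s|k|)^4,(s|k|)^{-1}\}$, and its sum over dyadic $s$ is bounded.
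\end{proof}

\begin{proof}[Proof of Theorem \ref{T:scalar}]
Expand $w(\alpha)=\sum_qw^qe^{i(q,\alpha)}$. Then $-\Delta w^q=ic_q\,q$. If $c_q\ne0$, apply Lemma \ref{L:local} to the real part of $w^q/(ic_q)$. For every $q$ we obtain
\[
|c_q|^2|(q,\tau_xu)|\lesssim\kappa_j\,r^{d-4}\sum_{|z-x|\le3r}|w^q_z|^2 .
\]
Multiply by $|e^{it(q,\tau_xu)}-1|^2$ and sum over $q$. By Parseval's identity, the term of the site $z$ on the right becomes the quantity in Lemma \ref{L:resp}. Define a finite measure $\mu$ on $[0,\infty)$ by
\[
\int\psi\,d\mu=r^{4-2d}\Av_x\sum_q|c_q|^2\,\psi\big(|(q,\tau_xu)|\big).
\]
Averaging over $x$ and using $\Av_z\E|w_z|\le m$, we get
\begin{equation}\label{E:mu}
\int\delta\,|e^{it\delta}-1|^2\,d\mu(\delta)\lesssim\kappa_j\min(tm,m^2)\qquad(t>0).
\end{equation}

For $y>0$ we have $\int_y^\infty|e^{i\theta}-1|^2\theta^{-2}d\theta\gtrsim\min(1,1/y)$. Hence, for $\delta\ge0$ and $t_0>0$,
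\[
t_0^{-2}|e^{it_0\delta}-1|^2\le2\delta\min(\delta,1/t_0)\lesssim\int_{t_0}^\infty\delta\,|e^{it\delta}-1|^2\,\frac{dt}{t^2}.
\]
Integrate this against $\mu$. By \eqref{E:D}, the left side becomes the first term in Lemma \ref{L:force}. With \eqref{E:mu} we conclude that
\[
a_j\lesssim\kappa_j\int_{t_0}^\infty\min(tm,m^2)\frac{dt}{t^2}+t_0^2\lesssim\kappa_j\,m\log(e+m/t_0)+t_0^2 .
\]
Take $t_0=1/J$. By \eqref{E:m}, $m^2\lesssim J^3$, so the logarithm is $\lesssim\log J$. Summing over $j$ in \eqref{E:m} gives
\[
m^2\lesssim1+m\log J\sum_{j=1}^J\kappa_j .
\]
Therefore $m\lesssim J\log J$ if $d=3$, and $m\lesssim\log^2J$ if $d=4$.
\end{proof}

\section{Decay of spin correlations}\label{S:spin}

Let $d\in\{2,3\}$, and let $\Phi$ be the free energy of \eqref{E:On} or \eqref{E:sg}. It is a concave function of $h$. For a cube $B$ of side $r$ let $e_B=r^{-d/2}\mathbf 1_Be_1$, a unit vector in the space of fields, and let $\partial_B$ be the derivative along $e_B$. Put
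\[
M_B(h)=r^{-d/2}\sum_{x\in B}\langle\sigma_x\cdot e_1\rangle=-\eps^{-1}\partial_B\Phi(h),\qquad Y(r)=\E M_B^2 .
\]
We shall show that $Y(r)\lesssim\Gamma(r)$, where
\[
\Gamma(r)=(1+\eps^{-2})\log(2r)\,\Theta(r),\qquad
\Theta(r)=\begin{cases}r^{1/3},&d=2,\\ r^2\log(2r),&d=3.\end{cases}
\]

\subsection{The cost of reversing the field in a cube}
As in \cite{AW,DHP}, we reverse the field in $B$ by a slow rotation and add the two senses of rotation. Let $2r\le L$, and let $x_B$ be the center of $B$. Fix a smooth function $\chi_1$ that equals $1$ on $[-\frac12,\frac12]^d$ and is supported in $(-1,1)^d$. Put $u_x=\pi\chi_1((x-x_B)/r)$. For a function $\Psi$ of the field let
\[
T\Psi(h)=\Psi(\Rot_uh)+\Psi(\Rot_{-u}h).
\]
The operator $T$ is self-adjoint in $L^2$, since $\Rot_u$ preserves the law of $h$.

\begin{lemma}\label{L:twist}
$\E(T\Phi-2\Phi)^2\lesssim\Theta(r)$.
\end{lemma}

\begin{proof}
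Let $g(t)=\Phi(\Rot_{tu}h)$, a stationary process with $g''\le\cE(u)\lesssim r^{d-2}$. By the rotation and translation invariance of the law of $h$, $\E g'(0)^2$ is the average over $h$ of the quantity \eqref{E:S} for the admissible function $F_h$. Comparing $u$ with $\Delta^2u$ gives $|\hat u(k)|\lesssim r^d(1+r|k|)^{-4}$. With $j=\lceil\log_2r\rceil$, Proposition \ref{P:key} yields
\[
\E g'(0)^2\lesssim r^{2d}\sum_{i=0}^j2^{-8(j-i)}16^{-i}\omega_i\lesssim r^{2d-4}\omega_j .
\]
Now $T\Phi-2\Phi=\int_0^1[g'(t)-g'(t-1)]\,dt$, and the integrand is at most $\cE(u)$. By Lemma \ref{L:one} its second moment is at most $8\cE(u)\E|g'(0)|\lesssim r^{2d-4}\omega_j^{1/2}\lesssim\Theta(r)$.
\end{proof}

\subsection{Decorrelation of distant cubes}
Two convex functions that are close have close derivatives, in the following sense.

\begin{lemma}\label{L:convex}
Let $\psi_0,\psi_1:\R\to\R$ be smooth and convex, with $|\psi_0'|,|\psi_1'|\le A$ for some $A\ge2$. Let $\lambda$ be a standard Gaussian variable and $\psi=\psi_1-\psi_0$. For every $\delta\in(0,1]$,
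\[
\E\psi'(\lambda)^2\lesssim\delta^{-2}\log A\ \E\psi(\lambda)^2+\delta\,\E\psi_0'(\lambda)^2+1 .
\]
\end{lemma}

\begin{lemma}\label{L:decor}
Let $B,B'$ be cubes of side $r$ at sup-distance at least $r$ in $\Lambda$. For every $\delta\in(0,1]$,
\[
|\E M_BM_{B'}|\lesssim\delta^{1/2}Y(r)+\delta^{-5/2}\Gamma(r).
\]
\end{lemma}

\begin{proof}
The functions $\psi_0=-2\Phi/\eps$ and $\psi_1=-T\Phi/\eps$ are convex in $h$. Since $u=\pi$ on $B$ and $u=0$ on $B'$, we have $\Rot_{\pm u}e_B=-e_B$ and $\Rot_{\pm u}e_{B'}=e_{B'}$. For $\psi=\psi_1-\psi_0$ the chain rule gives
\[
\partial_B\psi=-(T+2)M_B,\qquad\partial_{B'}\psi=(T-2)M_{B'} .
\]
Apply Lemma \ref{L:convex} with $A=2r^{d/2}$ to the coordinate of $h$ along $e_B$, conditionally on the orthogonal coordinates. Do the same along $e_{B'}$. With Lemma \ref{L:twist} this gives
\[
\E[(T+2)M_B]^2+\E[(T-2)M_{B'}]^2\lesssim\delta^{-2}\Gamma(r)+\delta Y(r).
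\]
Because $T$ is self-adjoint,
\[
4\E M_BM_{B'}=\E[M_{B'}\,(T+2)M_B]-\E[M_B\,(T-2)M_{B'}].
\]
By the Cauchy--Schwarz inequality, $|\E M_BM_{B'}|\lesssim\delta^{1/2}Y+\delta^{-1}\sqrt{Y\Gamma}$. The last term is at most $\delta^{1/2}Y+\delta^{-5/2}\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:spin}]
Let $K=8(5^d+1)^3$ and $Kr\le L$. Divide a cube of side $Kr$ into $K^d$ cubes of side $r$. Each of these is at sup-distance less than $r$ from at most $5^d$ of them, itself included. By Lemma \ref{L:decor},
\[
Y(Kr)\le5^dY(r)+CK^d\big[\delta^{1/2}Y(r)+\delta^{-5/2}\Gamma(r)\big].
\]
Fix $\delta$ so that $CK^d\delta^{1/2}\le1$. Since $\Gamma(Kr)\ge K^{1/3}\Gamma(r)=2(5^d+1)\Gamma(r)$,
\[
\frac{Y(Kr)}{\Gamma(Kr)}\le\frac12\,\frac{Y(r)}{\Gamma(r)}+C' .
\]
As $Y(1)\le1$, it follows that $Y(r)\lesssim\Gamma(r)$ when $r\le L$ is a power of $K$.

For general $r$, tile $\{0,\dots,r-1\}^d$ by maximal $K$-adic cubes. There are $O((r/s)^{d-1})$ tiles of side $s$, so
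\[
r^{d/2}Y(r)^{1/2}\lesssim r^{d-1}\sum_{s=K^i\le r}s^{1-d/2}\,\Gamma(s)^{1/2}\lesssim r^{d/2}\Gamma(r)^{1/2}.
\]
The last step holds because the summands grow geometrically.

It remains to include the thermal fluctuations. Let $Z=r^{-d/2}\sum_{x\in B}\sigma_x\cdot e_1$, so that $\partial_BM_B=\beta\eps\Var Z$. Gaussian integration by parts, as in \cite{SS}, gives $\beta\eps\,\E\Var Z\le Y(r)^{1/2}$. Hence
\[
\E\langle Z^2\rangle\le2Y(r)+(\beta\eps)^{-2}\lesssim(1+\beta^{-2})\Gamma(r).
\]
By isotropy, the left side in Theorem \ref{T:spin} equals $n\,r^{-d}\,\E\langle Z^2\rangle$.
\end{proof}

\section{Proofs of the auxiliary lemmas}\label{S:proofs}

\subsection{Balls}
\begin{proof}[Proof of Lemma \ref{L:balls}]
(1) The function $u^{r,s}$ is the $L$-periodization of the restriction to $\Z^d$ of
\[
U=s^{-d}\,\mathbf 1_{\{|\cdot|\le s\}}*\chi(\cdot/r).
\]
Here $U\ge0$, $U$ is supported in $\{|x|\le2r\}$, $|\nabla U|\lesssim r^{-1}$ and $|\nabla^2U|\lesssim r^{-2}$. Since $r\le L$, only a bounded number of periodic copies overlap. This gives the bounds on $\cE(u)$ and $\Delta u$. For $d\le4$, every closed ball of radius $s\ge1$ contains $\gtrsim s^d$ lattice points, so $\sum_{x\in\Z^d}U(x)\gtrsim r^d$. If $|k|\le1/(2r)$, then $\cos(k\cdot x)\ge\frac12$ on the support of $U$, and so $\operatorname{Re}\hat u(k)\gtrsim r^d$. All these properties pass to convex combinations.

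(2) The function $y\mapsto(g,b^s_y)$ is $L$-periodic. Its Fourier coefficient at $p\in\frac{2\pi}L\Z^d$ is $|\Lambda|^{-1}\hat g(p)\mathcal B_s(p)$, where $\mathcal B_s(p)=\int_{|y|\le s}e^{-ip\cdot y}dy$. The standard Bessel function estimate reads
\[
|\mathcal B_s(p)|^2\lesssim s^{2d}(1+s|p|)^{-d-1}.
\]
By Parseval's identity and the periodicity of $\hat g$, the integral in (2) equals
\[
\frac1{|\Lambda|}\sum_{k\in\Lambda^*}|\hat g(k)|^2\sum_{\nu\in\Z^d}|\mathcal B_s(k+2\pi\nu)|^2 .
\]
For $\nu\ne0$ we have $|k+2\pi\nu|\gtrsim|\nu|$. These terms sum to $\lesssim s^{d-1}\lesssim s^{2d}(1+s|k|)^{-d-1}$, which is also the bound for the term $\nu=0$.
\end{proof}

\subsection{Monotone increments}
Both remaining proofs use the increasing function $p(x)=x|x|$, which satisfies
\begin{equation}\label{E:p}
\tfrac12(x-y)^2\le|p(x)-p(y)|\le|x-y|\,(|x|+|y|).
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:one}]
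The variable $p(X)-p(X')$ has mean zero, and it is positive only when $0<X-X'\le a$. By \eqref{E:p},
\[
\E(X-X')^2\le2\E|p(X)-p(X')|=4\E[p(X)-p(X')]_+\le4a\,\E(|X|+|X'|).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:convex}]
Let $R=\sqrt{8\log A}\ge1$ and $s=\delta/R$. By the convexity of $\psi_1$ and then of $\psi_0$,
\[
\psi_1'(\lambda)\le\frac{\psi_1(\lambda+s)-\psi_1(\lambda)}s\le\frac{\psi(\lambda+s)-\psi(\lambda)}s+\psi_0'(\lambda+s).
\]
Together with the corresponding lower bound, this gives
\[
|\psi'(\lambda)|\le\frac1s\sum_{a\in\{0,\pm s\}}|\psi(\lambda+a)|+\big[\psi_0'(\lambda+s)-\psi_0'(\lambda-s)\big].
\]
We use this on the event $|\lambda|\le R$. Its complement contributes $\lesssim A^2e^{-R^2/2}\le1$ to $\E\psi'(\lambda)^2$. On $[-R,R]$ a shift by $s$ changes the Gaussian density by a bounded factor, since $sR\le1$. So the first term contributes $\lesssim s^{-2}\E\psi(\lambda)^2$.

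By \eqref{E:p}, the square of the bracket is at most $2[P(\lambda+s)-P(\lambda-s)]$, where $P=p\circ\psi_0'$ is nondecreasing. Shifting the Gaussian variable,
\[
\E[P(\lambda+s)-P(\lambda-s)]=2e^{-s^2/2}\,\E[P(\lambda)\sinh(s\lambda)]
\lesssim sR\,\E\psi_0'(\lambda)^2+A^2\,\E\big[e^{|\lambda|};|\lambda|>R\big].
\]
Here $sR=\delta$, and the last term is $\lesssim A^2e^{-R^2/4}=1$.
\end{proof}

\end{document}
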